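# Prime factors of values of Legendre polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a\ne 0,\pm1$ be a rational number, and let $P_n(x)$ denote the $n$th Legendre polynomial. We prove that the greatest prime factor of the numerator of $P_n(a)$ tends to infinity with $n$. The same is proved for the central Delannoy numbers, the Schröder numbers, the Motzkin numbers and the central trinomial coefficients. More precisely, each of these sequences still grows exponentially after all powers of finitely many given primes have been removed. The proof rests on an inequality of Ridout's type for complex and $p$-adic logarithms, in which the approximations may have the factor $\operatorname{lcm}(1,\dots,n)$ in their denominators.

MSC: Primary 11B37, Secondary 11J86, 11J61, 33C45, 05A10

Keywords: Legendre polynomial; greatest prime factor; Delannoy number; Motzkin number; interpolation determinant

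## 1. Introduction

Let $u$ be a nonzero integer. We write $P^+(u)$ for the greatest prime factor of $u$, with $P^+(\pm1)=1$. For a finite set $S$ of primes, $[u]_S$ is the largest divisor of $u$ composed of primes in $S$. In 1934, Mahler [M] proved that $P^+(u_n)\to\infty$ for every non-degenerate binary recurrence sequence. For later work, including recurrences of higher order, see [St] and [BE]. These results depend on writing $u_n$ as an exponential polynomial, which is in general impossible when the coefficients of the recurrence depend on $n$.

The classical example of such a recurrence is $(n+1)P_{n+1}=(2n+1)xP_n-nP_{n-1}$, satisfied by the Legendre polynomials
$$P_n(x)=\sum_{k=0}^n\binom nk\binom{n+k}k\Big(\frac{x-1}2\Big)^k.\tag{1.1}$$
For integers $b$ and $c$ we put $d=b^2-4c$ and, as in [Su],
$$T_n(b,c)=\sum_k\binom n{2k}\binom{2k}kb^{n-2k}c^k,\qquad M_n(b,c)=\sum_k\binom n{2k}\binom{2k}k\frac{b^{n-2k}c^k}{k+1}.\tag{1.2}$$
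Here $T_n(1,1)$ is the central trinomial coefficient, $M_n(1,1)$ is the Motzkin number, $T_n(3,2)=P_n(3)$ is the central Delannoy number, and $2M_{n-1}(3,2)$ is the Schröder number. For $d\ne0$ there is the classical relation
$$T_n(b,c)=(\sqrt d)^nP_n(b/\sqrt d).\tag{1.3}$$

Luca [Lu1, Lu2] gave lower bounds for the number of primes dividing the first $N$ terms of the Motzkin sequence and of other second order sequences with polynomial coefficients. Luca and Shparlinski [LS] showed that the greatest prime factor of the $n$th Apéry number is $\gg(\log n\log\log n)^{1/2}$ for $n$ in a set of density one, and their method applies to other second order sequences. These results do not exclude that infinitely many terms are composed of finitely many fixed primes. As far as we know, the analogue of Mahler's theorem has remained open for all four sequences named above.

In this paper we prove it. Let
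$$R=\max|b\pm2\sqrt c|,\qquad g=\gcd(b^2,c),\qquad \rho=R/\sqrt g,\tag{1.4}$$
and suppose that
$$bcd\ne0\quad\text{and}\quad b^2\notin\{-c,-2c,-3c\}.\tag{1.5}$$
Then $\rho>e$. We show that for $u_n=T_n(b,c)$ or $M_n(b,c)$, any finite set $S$ of primes and any $\varepsilon>0$,
$$\frac{|u_n|}{[u_n]_S}\ge\Big(\frac{\rho}{e^{1+\varepsilon}}\Big)^n\quad\text{for all large }n.\tag{1.6}$$
Hence $P^+(u_n)\to\infty$. In particular,
$$P^+\big(\text{numerator of }P_n(a)\big)\to\infty\quad\text{for every rational }a\ne0,\pm1.\tag{1.7}$$

The numbers $T_n(b,c)$ are denominators of Padé approximations to a logarithm. We treat these approximations by the interpolation method which OpenAI [O] introduced to prove that $\pi$ has irrationality exponent $2$. That method was extended to other logarithms in [LJZ] and [C], and analogues of Ridout's theorem [R] for $\pi$ are given in [Pi1, Pi2].

Our approximations contain the extra denominator $L_n=\operatorname{lcm}(1,\dots,n)$. A theorem of Ridout's type with a fixed set of primes would therefore give (1.6) only with $e^2$ in place of $e$, which says nothing about the four sequences. In Sections 2 and 3 we add a variable $Z$ to the construction of [O]. The congruence $(j+z)^p\equiv j+z^p\pmod p$ then gives a saving at most primes $p\le n$. Section 4 applies the resulting inequality, and Section 5 contains (1.6) and (1.7).

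For a place $v$ of a number field $\mathbb K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $\delta_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. The height of $r\in\mathbb K$ is $h(r)=\sum_v\delta_v\log^+|r|_v$. For each infinite $v$ we fix an embedding into $\mathbb C$ inducing it. We call $\lambda_v$ a *logarithm of $\alpha$ at $v$* in either of the following cases:

- $v$ is infinite, $\lambda_v\in\mathbb C$ and $e^{\lambda_v}=\alpha$;
- $v$ is finite, $|\alpha-1|_v<1$ and $\lambda_v=-\sum_{k\ge1}(1-\alpha)^k/k$.

## 2. Interpolation at the points $(\alpha^j,j,jr_1,\dots,jr_m)$

This section adapts [O, Section 2]. Lemma 2.1 and the passage from Lemma 2.2 to Theorem 2.1 are taken from there. The variable $Z$ requires changes in Lemma 2.2, so we give all the proofs.

Let $m,K$ be positive integers and let $\theta,\sigma,w,V$ be positive rational numbers such that
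$$(1+\sigma)\theta\le1,\quad \theta^{-1}\le V\le K,\quad \sigma w>(m+2)V,\quad (1+2\sigma)^{m+2}Kw\theta^m<V^2.\tag{2.1}$$
Put $\sigma_0=\sigma/(m+2)$. We index the coordinates $Y,Z,X_1,\dots,X_m$ of $\mathbb C^{m+2}$ by $I=\{Y,Z,1,\dots,m\}$. For positive integers $n_1,\dots,n_m$ put $\mathbf n=(n_1,\dots,n_m)$ and define two systems of weights on $I$:
$$\omega=(w,1,n_1,\dots,n_m),\qquad \nu=(V,V,n_1/\theta,\dots,n_m/\theta).$$
We assume that
$$\prod_{i\in A}\omega_i>k!\,\sigma_0^{-k}\prod_{i\in B}\nu_i\tag{2.2}$$
whenever $A,B\subset I$ have $k$ elements each, their symmetric difference contains an integer, and the largest such integer lies in $A$. An integer lying in both sets contributes only a factor $\theta$ to the ratio of the two sides. Hence (2.2) holds as soon as each $n_i$ is large enough in terms of $m,K,\theta,\sigma,w,V$ and $n_1,\dots,n_{i-1}$.

Let $\alpha,r_1,\dots,r_m$ be any nonzero complex numbers, and let $Q_j=(\alpha^j,j,jr_1,\dots,jr_m)$ for $0\le j<K$. At $Q_j$ we use the local coordinates $t,z,u_1,\dots,u_m$ given by
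$$Y=\alpha^j(1+t),\qquad Z=j+z,\qquad X_i=jr_i+u_i+\log(1+t).\tag{2.3}$$
The *degree* of a polynomial is taken with the weights $\omega$, and its *order* at $Q_j$ with the weights $\nu$. Thus $Y^kZ^lX^{\mathbf a}$ has degree $wk+l+\mathbf n\cdot\mathbf a$, and $t^sz^qu^\beta$ has order $V(s+q)+\mathbf n\cdot\beta/\theta$.

On $Y\ne0$ we have the commuting frame
$$D_Y=Y\frac\partial{\partial Y}+\sum_{i=1}^m\frac\partial{\partial X_i},\qquad D_Z=\frac\partial{\partial Z},\qquad D_i=\frac\partial{\partial X_i}.$$
In the coordinates (2.3) these fields are $(1+t)\partial/\partial t$, $\partial/\partial z$ and $\partial/\partial u_i$. So $D^\gamma$ does not raise the degree, and it lowers the order by at most $\nu\cdot\gamma$. A subset of $I$ is called a *$\partial$-basis* (a *$D$-basis*) for a variety $W$ if the corresponding coordinate fields (fields $D$) form a basis of the normal space at a general point of $W$.

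**Lemma 2.1.** *Let $W$ be an irreducible component, of codimension $k\ge1$, of the common zero set in $Y\neq0$ of some polynomials $f$ of degree at most $N$. Suppose that $D^\gamma f=0$ on $W$ for all these $f$ whenever $\nu\cdot\gamma<\sigma_0N$. If $A$ is a $\partial$-basis and $B$ is a $D$-basis for $W$, then*
$$\prod_{i\in A}\omega_i\le k!\,\sigma_0^{-k}\prod_{i\in B}\nu_i.$$

Proof. Let $Q$ be a general point of $W$. The flows of the $D_i$ $(i\in B)$, started on $W$, give analytic functions $y_i$ near $Q$ such that $W=\{y=0\}$. By hypothesis every $f$ lies in the ideal generated by the $y^\gamma$ with $\nu\cdot\gamma\ge\sigma_0N$. The affine space through $Q$ spanned by the directions in $A$ is transversal to $W$. On it the $y_i$ are local coordinates, and $Q$ is an isolated common zero of the $f$. Hence $k$ general linear combinations of the $f$ have an isolated zero there, of multiplicity
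$$\mu\ge\#\{\gamma\in\mathbb Z_{\ge0}^B:\nu\cdot\gamma<\sigma_0N\}\ge\frac{(\sigma_0N)^k}{k!\prod_{i\in B}\nu_i}.$$

Let $q$ be the denominator of $w$. Substitute $c_i+z_i^{q\omega_i}$ for the coordinate with index $i\in A$, where the $c_i$ are general constants. Then $Q$ has $\prod_{i\in A}q\omega_i$ preimages, each of multiplicity $\mu$, and the new equations have ordinary degree at most $qN$. Bézout's inequality for isolated zeros gives $\mu\prod_{i\in A}\omega_i\le N^k$, and the assertion follows.

Let $C\subset\mathbb C^{m+2}$ be an irreducible curve. With $\mathfrak q$ running over its smooth projective model, put
$$\deg C=\sum_{\mathfrak q}\max\Big(0,-\frac{\operatorname{ord}_{\mathfrak q}Y}{w},-\operatorname{ord}_{\mathfrak q}Z,\ \max_i\frac{-\operatorname{ord}_{\mathfrak q}X_i}{n_i}\Big),$$
$$\operatorname{mult}C=\sum_j\sum_{\mathfrak q\mapsto Q_j}\min\Big(\frac{\operatorname{ord}_{\mathfrak q}t}V,\frac{\operatorname{ord}_{\mathfrak q}z}V,\ \min_i\frac{\theta\operatorname{ord}_{\mathfrak q}u_i}{n_i}\Big).$$

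**Lemma 2.2.** *For every irreducible curve $C$ we have $\deg C\ge(1+\sigma)\operatorname{mult}C$.*

Proof. Suppose that the inequality fails, so that $C$ contains some $Q_j$. Let $F\ne0$ be a polynomial of degree at most $N$, with order at least $(1+2\sigma)N$ at every $Q_j$ on $C$. We claim that $C\cap\{Y\ne0\}$ lies in an irreducible component $W$ of the common zero set of some derivatives $D^\gamma F$, such that either

(a) $Y$ and some $X_i$ are constant on $W$, or

(b) $Z$ is constant on $W$.

Let $\nu\cdot\gamma\le\sigma N$. On $C$ the function $D^\gamma F$ has at most $N\deg C$ poles and at least $(1+\sigma)N\operatorname{mult}C$ zeros, so it vanishes identically. For $0\le s\le m+2$ consider the common zero set in $Y\ne0$ of the $D^\gamma F$ with $\nu\cdot\gamma\le s\sigma_0N$. Choose components $W_0\supset\dots\supset W_{m+2}$ of these sets containing $C\cap\{Y\neq 0\}$. Their dimensions lie between $1$ and $m+1$, so $W_s=W_{s+1}$ for some $s$. Lemma 2.1 applies to $W=W_s$.

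We work in the cotangent space at a general point of $W$. The forms dual to the frame $D$ are $dY/Y$, $dZ$ and $\varphi_i=dX_i-dY/Y$. Put
$$J=\{i:\varphi_i\notin\langle\varphi_{i+1},\dots,\varphi_m\rangle\},\qquad J'=\{i:\varphi_i\notin\langle dY,dZ,\varphi_1,\dots,\varphi_{i-1}\rangle\}.$$
Both $(\varphi_i)_{i\in J}$ and $(dX_i)_{i\in J'}$ can be completed to bases of the cotangent space by some of $dY,dZ$. Taking complements, we get a $D$-basis $B$ which omits exactly the integers in $J$, and a $\partial$-basis $A$ which omits exactly the integers in $J'$.

Suppose that $J\ne J'$, and let $i$ be the largest integer in their symmetric difference. If $i\in J$, then $i\in A\setminus B$, and (2.2) contradicts Lemma 2.1. If $i\in J'$, then $\varphi_i$ is a combination of the $\varphi_j$ with $j\in J$ and $j>i$. These $j$ lie in $J'$, contrary to the independence of $(\varphi_j)_{j\in J'}$. Hence $J=J'$.

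Assume that some $i$ is not in $J$. Then $\varphi_i$ lies both in $\langle\varphi_j:j\in J,\,j>i\rangle$ and in $\langle dY,dZ\rangle+\langle\varphi_j:j\in J,\,j<i\rangle$. As $J=J'$, these spaces meet only in $0$. So $dX_i=dY/Y$ on $W$. On a complete curve where $Y$ is not constant, $dY/Y$ has a nonzero residue while $dX_i$ has none. Therefore $Y$ and $X_i$ are constant on $W$, and (a) holds.

Assume next that $J=\{1,\dots,m\}$. Then $W=W'\times\mathbb C^m$, where $W'$ is a point or a curve in the $(Y,Z)$-plane. A point gives (b). Otherwise let $G(Y,Z)=0$ be the irreducible equation of $W'$. One of $D_Y,D_Z$ is transversal to $W$, so $G$ divides $F$ at least $\sigma_0N/V$ times. Thus $G$ has degree at most $V/\sigma_0<w$. Hence $G$ does not involve $Y$, and (b) holds. The claim is proved.

We now choose $F$. As $N\to\infty$, the number of conditions at the $K$ points, divided by the number of coefficients, tends to $(1+2\sigma)^{m+2}Kw\theta^m/V^2<1$. So a suitable $F$ exists. If it leads to (b), then $C$ contains only one $Q_j$. In that case we can take a new $F$ not involving $Z$, because the corresponding ratio tends to $(1+2\sigma)^{m+1}w\theta^m/V$, which is less than $1$ since $K\ge V$. The new $W$ is invariant under translations of $Z$, so it satisfies (a).

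Thus $Y$ and some $X_i$ are constant on $C$ in all cases. As $r_i\ne0$, the curve contains only one $Q_j$, and $t=0$ on $C$. One of the coordinates $Z,X_1,\dots,X_m$ is not constant on $C$; call it $x$, and let $\iota$ be its index. Comparing the zeros and poles of $x-x(Q_j)$ gives $\nu_\iota\operatorname{mult}C\le\omega_\iota\deg C$. But $\nu_\iota/\omega_\iota\ge1/\theta\ge1+\sigma$, which is a contradiction.

**Theorem 2.1.** *There are arbitrarily large integers $H$ such that the terms of order less than $H$ at $Q_0,\dots,Q_{K-1}$ of a polynomial of degree at most $H$ can be prescribed arbitrarily.*

Proof. Choose a positive integer $N$ such that all $N/\omega_i$ and $N/\nu_i$ are integers. Embed $\mathbb C^{m+2}$ in projective space by the monomials of degree at most $N$. Let $\mathcal X$ be the closure of the image and $\mathcal L$ its hyperplane class. Let $\mathcal I$ be the ideal sheaf of finite colength which is trivial away from the $Q_j$ and whose completion at $Q_j$ is generated by $t^{N/V}$, $z^{N/V}$ and the $u_i^{N\theta/n_i}$. Let $\pi$ be the blow-up of $\mathcal I$, with exceptional divisor $E$.

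If $\Gamma$ is the strict transform of the closure of a curve $C\subset\mathbb C^{m+2}$, then $\pi^*\mathcal L\cdot\Gamma=N\deg C$ and $E\cdot\Gamma=N\operatorname{mult}C$. Any other curve is either disjoint from $E$ or contracted by $\pi$, and in the second case $E\cdot\Gamma<0$. So $\pi^*\mathcal L-(1+\sigma)E$ is nef by Lemma 2.2. Since $k\pi^*\mathcal L-E$ is ample for large $k$, it follows that $\pi^*\mathcal L-E$ is ample ([La, Corollary 1.4.10]).

For large $k$ we have $\pi_*\mathcal O(-kE)=\mathcal I^k$, and the higher direct images vanish. Serre's vanishing theorem now gives $H^1(\mathcal X,\mathcal I^k(k\mathcal L))=0$ for large $k$. Hence the sections of $k\mathcal L$ map onto $\mathcal O/\mathcal I^k$. For large $k$ these sections are polynomials of degree at most $kN$, and the elements of $\mathcal I^k$ have order at least $kN$. So we may take $H=kN$.

## 3. A general inequality for $\log\alpha$

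**Lemma 3.1.** *Let $\Delta$ be a determinant of size $M$ over $\mathbb C$ or $\mathbb K_v$, with entries $\sum_\iota x_{i\iota}y_{\iota j}$, where $\iota$ runs over a countable set. Suppose that $f(\iota)\ge0$, $f_0\ge0$,*
$$\sum_\iota|x_{i\iota}|e^{f(\iota)}\le e^{\xi_i},\qquad|y_{\iota j}|\le e^{\zeta_j},$$
*and that $f(\iota)<f_0$ for at most $M'$ indices $\iota$. Then*
$$\log|\Delta|\le\log M!+\sum_i\xi_i+\sum_j\zeta_j-(M-M')f_0.$$

Proof. We have $\Delta=\sum x_{1\iota_1}\cdots x_{M\iota_M}\det(y_{\iota_ij})$. A term vanishes unless the $\iota_i$ are distinct, and in that case $\sum_if(\iota_i)\ge(M-M')f_0$. It remains to apply the triangle inequality.

We can now prove the inequality on which the rest of the paper depends.

**Theorem 3.1.** *Let $\mathbb K$ be a number field, $\alpha\in\mathbb K^*$, and let $\mathcal S$ be a finite set of places containing the infinite ones. Let $\mathcal S_1\subset\mathcal S$, and for $v\in\mathcal S_1$ let $\lambda_v$ be a logarithm of $\alpha$ at $v$. Let $\varepsilon,C>0$. If $n$ is large enough, then every $r\in\mathbb K^*$ with $h(r)\le Cn$ satisfies*
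$$\sum_{v\in\mathcal S_1}\delta_v\log|r-\lambda_v|_v+\sum_{v\in\mathcal S\setminus\mathcal S_1}\delta_v\log^+|r|_v+2\sum_{v\notin\mathcal S}\delta_v\log^+|L_nr|_v\ge-(1+\varepsilon)n.\tag{3.1}$$

Proof. Suppose that (3.1) fails for a sequence of pairs $(n,r)$ with $n\to\infty$. After division by $n$, the terms with $v\in\mathcal S$ and the last sum are bounded above. Pass to a subsequence on which they converge in $[-\infty,\infty)$. We then find nonzero real numbers $\tau_v$ $(v\in\mathcal S)$ and $\eta>0$ with
$$1+2\eta+\sum_{v\in\mathcal S}\delta_v\tau_v<0,\tag{3.2}$$
such that $\tau_v<0$ only if $v\in\mathcal S_1$, and all but finitely many of our pairs satisfy
$$|r|_v\le e^{\tau_vn}\ \ (\tau_v>0),\qquad|r-\lambda_v|_v\le e^{\tau_vn}\ \ (\tau_v<0),\qquad\sum_{v\notin\mathcal S}\delta_v\log^+|L_nr|_v\le\eta n.\tag{3.3}$$

*The determinant.* Fix a rational $\theta\in(\frac12,1)$, a real $A\in(0,\sqrt\theta)$ and an integer $V\ge2$. Put $\kappa=\frac12\log(1/\theta)$. For large $m$ the numbers
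$$K=\lceil\theta^{-m/2}\rceil,\qquad w=(1-m^{-2})\frac{V^2}{K\theta^m},\qquad\sigma=m^{-4}$$
satisfy (2.1), and $K/w\le2/V^2$. Choose pairs $(n_1,r_1),\dots,(n_m,r_m)$ satisfying (3.3), one after another, so that

- (2.2) holds and $n_{i+1}>Vn_i$;
- $\log(2Kn_i)\le n_i/m$ for all $i$;
- $n_1/V$ exceeds every prime lying below a place of $\mathcal S$.

Finally take $H$ as in Theorem 2.1, sufficiently large in terms of all these data.

From now on $o(1)$ is a quantity which tends to $0$ as $m\to\infty$ with $\theta,A,V$ fixed, and $o(H)=H\cdot o(1)$. The constants in $O(1/V)$ and $O(H/V)$ depend only on $\alpha$, $\mathcal S$ and the $\lambda_v$. We shall use repeatedly that
$$Kk=O(H/V)\ \text{ if }wk\le H,\qquad\prod_i(2Kn_i)^{b_i}=e^{o(H)}\ \text{ if }\mathbf n\cdot\mathbf b\le H.$$

Consider the matrix whose columns are indexed by the monomials $F=Y^kZ^lX^{\mathbf a}$ of degree at most $H$, and whose rows are indexed by the $(j,s,q,\beta)$ with $0\le j<K$ and $V(s+q)+\mathbf n\cdot\beta/\theta<H$. The entry is the coefficient of $t^sz^qu^\beta$ in $F$ after the substitution (2.3). Let $M$ be the number of rows. By Theorem 2.1 some $M$ columns have a nonzero determinant $\Delta\in\mathbb K$. Put
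$$\Delta_v=\frac{\log|\Delta|_v}{MH}.$$

As $H\to\infty$, the number of all columns is asymptotic to
$$\frac{H^{m+2}}{(m+2)!\,w\,n_1\cdots n_m},\tag{3.4}$$
and $M$ is asymptotic to $1-m^{-2}$ times this. By the formula for the centroid of a simplex, the means of $l$ and of $n_ia_i$ over all columns are asymptotic to $H/(m+3)$. The mean of $n_i\beta_i$ over the rows is asymptotic to $\theta H/(m+3)$. Also $0\le l,n_ia_i\le H$. Thus the means over *any* $M$ distinct columns, and over the rows, satisfy
$$\bar l=\frac Hm+O\Big(\frac H{m^2}\Big),\qquad n_i\bar a_i=\frac Hm+O\Big(\frac H{m^2}\Big),\qquad n_i\bar\beta_i=\frac{\theta H}m+O\Big(\frac H{m^2}\Big),\tag{3.5}$$
with absolute constants.

If $\psi(t,z)$ has order at least $n_i/\theta$, the substitution $u_i\mapsto u_i+\psi$ acts unipotently on power series modulo terms of order at least $H$. So it does not change $\Delta$. In particular, we may replace $\log(1+t)$ in the formula (2.3) for $X_i$ by
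$$G_i(t)=\sum_{1\le k<n_i/(\theta V)}\frac{(-1)^{k-1}t^k}k.$$
We do so in the first and third cases below. Let $\chi_v=1$ if $v$ is infinite, and $\chi_v=0$ otherwise.

*Places $v\in\mathcal S$ with $\tau=\tau_v>0$.* For each $j$ expand a column as
$$F=\sum_{k,q,\mathbf b}c_\iota(F)\,Y^k(Z-j)^q\prod_i(X_i-jr_i)^{b_i},\qquad\iota=(j,k,q,\mathbf b),$$
where $wk\le H$, $q\le H$ and $\mathbf n\cdot\mathbf b\le H$. Put $f(\iota)=\tau\,\mathbf n\cdot\mathbf b$ and $y_{\iota F}=c_\iota(F)e^{f(\iota)}$. (At a finite place, positive real scaling factors, here and below, stand for elements of $\mathbb K_v$ of that absolute value up to a bounded factor.) For $F=Y^kZ^lX^{\mathbf a}$, the binomial theorem and (3.3) give
$$\log|y_{\iota F}|_v\le\chi_v\,l\log K+\tau\,\mathbf n\cdot\mathbf a+o(H).$$
In the row $(j,s,q,\beta)$, the number $c_\iota(F)$ with the same $j$ and $q$ is multiplied by the coefficient of $t^su^\beta$ in $\alpha^{jk}(1+t)^k\prod_i(u_i+G_i(t))^{b_i}$. This coefficient has absolute value at most $\exp(O(H/V)+o(H))$.

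The total number of indices $\iota$ is $e^{o(H)}$. The number with $f(\iota)<\tau AH$ is at most
$$2K\cdot\frac Hw\cdot H\cdot\frac{(AH)^m}{m!\,n_1\cdots n_m}=O(m^2KA^m)M=o(M),$$
by (3.4) and $A<\sqrt\theta$. Since $(\log K)/m\to\kappa$, Lemma 3.1 and (3.5) give
$$\Delta_v\le\chi_v\kappa+(1-A)\tau_v+O(1/V)+o(1).\tag{3.6}$$

*Places $v\in\mathcal S$ with $\tau=\tau_v<0$.* If $v$ is infinite, put
$$E(x)=e^x,\quad\Lambda(x)=x,\quad x_j(t)=j\lambda_v+\log(1+t),\quad t_0=\tfrac12,\quad R_0=K(|\lambda_v|+1),\quad R_1=2R_0.$$
If $v$ is finite, fix $t_0\in(0,1)$ with $|\alpha-1|_v\le t_0$ and put
$$E(x)=1+x,\quad\Lambda(x)=\log(1+x),\quad x_j(t)=\alpha^j(1+t)-1,\quad R_0=t_0,\quad R_1=\sqrt{t_0}.$$
In both cases $E$ and $\Lambda$ are analytic for $|x|_v\le R_1$. For $|t|_v\le t_0$ we have
$$|x_j(t)|_v\le R_0,\qquad E(x_j(t))=\alpha^j(1+t),\qquad\Lambda(x_j(t))=j\lambda_v+\log(1+t).$$
Write $R_1/R_0=e^{2\gamma}$. The number $\gamma>0$ does not depend on $m$ or $V$. Expand
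$$F\big(E(x),Z,\Lambda(x)+U_1,\dots,\Lambda(x)+U_m\big)=\sum_{\iota=(\mu,l,\mathbf b)}c_\iota(F)\,x^\mu Z^lU^{\mathbf b},$$
where $\mu\ge0$, $l\le H$ and $\mathbf n\cdot\mathbf b\le H$. Only the exponent $l$ of $Z$ in $F$ occurs. Put $y_{\iota F}=c_\iota(F)R_1^\mu K^{\chi_vl}$. By Cauchy's inequality,
$$\log|y_{\iota F}|_v\le\chi_v\,l\log K+O(H/V)+o(H).$$

The substitution (2.3) amounts to $x=x_j(t)$, $Z=j+z$ and $U_i=j(r_i-\lambda_v)+u_i$. So by (3.3) the multiplier of $y_{\iota F}$ in the row $(j,s,q,\beta)$ has absolute value at most
$$\exp\big(-2\gamma\mu-|\tau|\,\mathbf n\cdot(\mathbf b-\beta)+s\log(1/t_0)+o(H)\big).$$
Here $s\le H/V$. Put $f(\iota)=\gamma\mu+|\tau|\,\mathbf n\cdot\mathbf b$. Then in Lemma 3.1 we may take $\xi=|\tau|\,\mathbf n\cdot\beta+O(H/V)+o(H)$ for this row.

If $f(\iota)<|\tau|AH$, then $\mu\le|\tau|H/\gamma$ and $\mathbf n\cdot\mathbf b<AH$. By (3.4) there are $O(m^2wA^m)M=o(M)$ such indices. Lemma 3.1 and (3.5) give
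$$\Delta_v\le\chi_v\kappa+(A-\theta)\tau_v+O(1/V)+o(1).\tag{3.7}$$

*Places $v\notin\mathcal S$.* Let $\gamma_i$ be whichever of $1/r_i$ and $L_{n_i}$ has the smaller absolute value at $v$. Then $\gamma_ir_i$ and $\gamma_iG_i(t)$ are $v$-integral, and
$$-\log|\gamma_i|_v=\log^+|L_{n_i}r_i|_v-\log|L_{n_i}|_v.\tag{3.8}$$
Put $X_i'=\gamma_iX_i$ and $u_i'=\gamma_iu_i$, and form the determinant $\Delta'$ with $X',u'$ in place of $X,u$. Then
$$\Delta=\Delta'\prod_i\gamma_i^{-M(\bar a_i-\bar\beta_i)},\qquad|\Delta'|_v\le\max(1,|\alpha|_v)^{MKH/w},\tag{3.9}$$
because the entries of $\Delta'$ are $v$-integral apart from the factors $\alpha^{jk}$.

We improve this bound when $v$ lies above a prime $p$ with $n_i/(\theta V)\le p\le n_i$. For different $i$ these ranges are disjoint. For such $p$, the polynomial $G_i$ is $v$-integral and $|\gamma_i|_v\le|p|_v$. Put
$$\Phi=X_i'-\gamma_ir_iZ^p.$$
As $(j+z)^p\equiv j+z^p\pmod p$, at every point $Q_j$ we have
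$$\Phi=j\gamma_ir_i+u_i'+\gamma_iG_i(t)-\gamma_ir_i(j+z)^p\equiv u_i'-\gamma_ir_iz^p\pmod p.$$
The order of $z^p$ is $Vp\ge n_i/\theta$. So the substitution $u_i'\mapsto u_i'+\gamma_ir_iz^p$ does not change $\Delta'$. After it, $\Phi=u_i'+p\psi_j(t,z)$ with a $v$-integral polynomial $\psi_j$.

Since $X_i'=\Phi+\gamma_ir_iZ^p$ and $p\le n_i$, every column of $\Delta'$ is a $v$-integral linear combination of the columns belonging to the products
$$Y^kZ^l\Phi^{a_i}\prod_{i'\ne i}(X'_{i'})^{a_{i'}},\qquad wk+l+\mathbf n\cdot\mathbf a\le H.$$
The entry of such a product in the row $(j,s,q,\beta)$ is $\alpha^{jk}p^{a_i-\beta_i}$ times a $v$-integer. Expand $\Delta'$ by multilinearity. A nonzero term involves $M$ distinct triples $(k,l,\mathbf a)$, so (3.5) applies to it. Therefore
$$\frac{\log|\Delta'|_v}{MH}\le\frac Kw\log^+|\alpha|_v-\Big(\frac{1-\theta}m+O(m^{-2})\Big)\frac{\log p}{n_i}.\tag{3.10}$$

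No place above these primes lies in $\mathcal S$. By the prime number theorem,
$$\log L_{n_i}=(1+o(1))n_i,\qquad\sum_{n_i/(\theta V)\le p\le n_i}\log p=\Big(1-\frac1{\theta V}+o(1)\Big)n_i.$$
Thus the saving in (3.10) cancels the contribution of $L_{n_i}$ in (3.8), up to $O(1/V)+o(1)$. From (3.3), (3.5) and (3.8)–(3.10) we obtain
$$\sum_{v\notin\mathcal S}\delta_v\Delta_v\le(1-\theta)\eta+O(1/V)+o(1).\tag{3.11}$$

*Conclusion.* The product formula gives $\sum_v\delta_v\Delta_v=0$, and $\sum_v\delta_v\chi_v=1$. Insert (3.6), (3.7) and (3.11). Let $m\to\infty$, then $V\to\infty$ and $A\to\sqrt\theta$. This gives
$$0\le\frac12\log\frac1\theta+(1-\theta)\eta+(1-\sqrt\theta)\sum_{\tau_v>0}\delta_v\tau_v+(\sqrt\theta-\theta)\sum_{\tau_v<0}\delta_v\tau_v.$$
Dividing by $1-\sqrt\theta$ and letting $\theta\to1$, we get $0\le1+2\eta+\sum_v\delta_v\tau_v$. This contradicts (3.2), and so (3.1) holds.

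## 4. Lower bounds for $A_nT_n(b,c)+B_nT_{n+1}(b,c)$

The following Padé approximations to the logarithm are classical; see [AR]. Put
$$U_n(z)=z^nP_n\Big(1+\frac2z\Big),\qquad W_n(z)=z^{n+1}\int_0^1\frac{P_n(1+2/z)-P_n(1-2t)}{1+zt}\,dt.$$

**Lemma 4.1.** *The functions $U_n$ and $L_nW_n$ are polynomials of degree at most $n$ with integer coefficients. For $z\notin(-\infty,-1]$,*
$$J_n(z):=U_n(z)\log(1+z)-W_n(z)=z^{2n+1}\int_0^1\frac{t^n(1-t)^n}{(1+zt)^{n+1}}\,dt.\tag{4.1}$$
*Moreover, $U_nW_{n+1}-U_{n+1}W_n$ is a nonzero constant times $z^{2n+1}$.*

Proof. By (1.1), $P_n(1-2t)\in\mathbb Z[t]$. Put $t_0=-1/z$, so that $1+zt=z(t-t_0)$. The first assertion follows by dividing $t_0^k-t^k$ by $t-t_0$ and integrating term by term.

By definition $J_n(z)=z^{n+1}\int_0^1P_n(1-2t)(1+zt)^{-1}dt$. Rodrigues' formula says that $n!\,P_n(1-2t)$ is the $n$th derivative of $t^n(1-t)^n$. Integrating by parts $n$ times gives (4.1).

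Finally, $U_nW_{n+1}-U_{n+1}W_n=U_{n+1}J_n-U_nJ_{n+1}$. This polynomial has degree at most $2n+1$. It vanishes at $0$ to order exactly $2n+1$, because $U_{n+1}(0)\ne0$.

Now let $bcd\ne0$, and let $x,y$ be the roots of $X^2-bX+c$. Put $\mathbb K=\mathbb Q(x)$, $\alpha=x/y$ and $z=\alpha-1$. Then $d=(x-y)^2$, and by (1.3),
$$T_n:=T_n(b,c)=y^nU_n(z).$$
Put $T_n^*=y^nW_n(z)$. Let $R_v=R$ for infinite $v$, and $R_v=\max(|x|_v,|y|_v)$ for finite $v$. In the second case $R_v^2=\max(|b^2|_v,|c|_v)=|g|_v$. Hence
$$\sum_v\delta_v\log R_v=\log\rho.\tag{4.2}$$

**Lemma 4.2.** *Let $v$ be a place of $\mathbb K$ and $n\ge1$.*

(i) *If $v$ is finite, then $|T_n|_v\le R_v^n$ and $|L_nT_n^*|_v\le R_v^n$. If $v$ is infinite, then $|T_n|_v\le R^n$ and $|T_n^*|_v=O(n^2R^n)$.*

(ii) *We have $|d|_v\le R_v^2$. If $|d|_v<R_v^2$, then $\alpha$ has a logarithm $\lambda_v$ at $v$ such that*
$$|\lambda_vT_n-T_n^*|_v=O\big(n(|d|_v/R_v)^n\big).$$

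Proof. Let $v$ be finite. By Lemma 4.1, $T_n$ and $L_nT_n^*$ are forms of degree $n$ in $x,y$ with integer coefficients. This gives (i), and clearly $|d|_v\le R_v^2$. If this inequality is strict, then $|y|_v=R_v$ and $|z|_v^2=|d|_v/R_v^2<1$. The coefficient of $z^k$ in the power series $J_n(z)$ is zero for $k\le2n$, and has absolute value at most $k$ for $k>2n$. So $|y^nJ_n(z)|_v=O(nR_v^n|z|_v^{2n})$, which is (ii).

Let $v$ be infinite. From $T_n=\frac1\pi\int_0^\pi(b+2\sqrt c\cos\phi)^nd\phi$ we get $|T_n|\le R^n$.

If $c<0$, then $R^2=d$, $|yz|=R$ and $-1/z\in(0,1)$. Since $|P_n'|\le n(n+1)/2$ on $[-1,1]$, the definition of $W_n$ gives $|T_n^*|\le n(n+1)R^n$.

If $c>0$, then $R=|b|+2\sqrt c$, $|d|<R^2$ and $\alpha\notin(-\infty,0]$. Take the principal values of $\lambda_v=\log\alpha$ and $\sqrt\alpha$. Then $\sqrt\alpha+1/\sqrt\alpha=|b|/\sqrt c$. In (4.1) put $t=1/(1+s)$, and move the path of integration to the ray $s=u\sqrt\alpha$, $u>0$. The poles $s=-1$ and $s=-\alpha$ are not crossed, and we get
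$$J_n(z)=\frac{z^{2n+1}}{(\sqrt\alpha)^{n+1}}\int_0^\infty\Big(u+\frac1u+\frac{|b|}{\sqrt c}\Big)^{-n-1}\frac{du}u.$$
As $|y\sqrt\alpha|=\sqrt c$, this gives $|y^nJ_n(z)|=O((|d|/R)^n)$. Thus (ii) holds, and the bound for $T_n^*=\lambda_vT_n-y^nJ_n(z)$ follows.

**Theorem 4.1.** *Let $b,c$ be integers satisfying (1.5). Let $A_n,B_n$ be integers, not both zero, with $\log(|A_n|+|B_n|)=o(n)$, and put*
$$u_n=A_nT_n(b,c)+B_nT_{n+1}(b,c).$$
*If $b^2\in\{c,2c,3c\}$, assume also that $|u_n|^{1/n}\to R$. Then $\rho>e$. For every finite set $S$ of primes and every $\varepsilon>0$, we have for all large $n$*
$$u_n\ne0\quad\text{and}\quad\frac{|u_n|}{[u_n]_S}\ge\Big(\frac\rho{e^{1+\varepsilon}}\Big)^n.$$

Proof. Write $b^2=gb_0$ and $|c|=gc_0$. If $c>0$, then $\rho=\sqrt{b_0}+2\sqrt{c_0}\ge3$. If $c<0$, then $\rho^2=b_0+4c_0\ge8$ by (1.5). So $\rho>e$.

We may enlarge $S$ so that it contains the prime factors of $d$, and hence those of $g$. Let $\mathcal S$ consist of the infinite places and the places above $S$. Let $\mathcal S_1\subset\mathcal S$ be the set of $v$ with $|d|_v<R_v^2$, and put $\ell_v=\log(R_v^2/|d|_v)$. By (4.2), Lemma 4.2(ii) and the product formula,
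$$\sum_{v\in\mathcal S_1}\delta_v\ell_v=2\log\rho.\tag{4.3}$$
Put $u_n^*=A_nT_n^*+B_nT_{n+1}^*$. By Lemma 4.1, $u_n$ and $u_n^*$ are not both zero. Lemma 4.2 gives
$$\begin{aligned}&\max(|u_n|_v,|L_{n+1}u_n^*|_v)\le1=R_v^n&&(v\notin\mathcal S),\\&\max(|u_n|_v,|u_n^*|_v)\le R_v^ne^{o(n)}&&(v\in\mathcal S),\\&|\lambda_vu_n-u_n^*|_v\le R_v^ne^{-n\ell_v+o(n)}&&(v\in\mathcal S_1).\end{aligned}\tag{4.4}$$

If $u_n=0$, the product formula for $u_n^*$ and (4.2)–(4.4) give
$$0\le-n\log\rho+\log L_{n+1}+o(n)=n(1-\log\rho)+o(n).$$
This is false for large $n$. So $u_n\ne0$ for large $n$. Put $r=u_n^*/u_n$; then $h(r)=O(n)$ by (4.4).

We check that (3.1) holds for $r$ when $n$ is large, with $n+1$ and $\varepsilon/2$ in place of $n$ and $\varepsilon$. For $r\ne0$ this is Theorem 3.1. For $r=0$ it is obvious unless some $\lambda_v$ is zero. In that case $\alpha$ is a root of unity. Since $\alpha+1/\alpha=b^2/c-2$ and $bd\ne0$, we then have $b^2\in\{c,2c,3c\}$. The infinite place lies in $\mathcal S_1$ and has $\lambda_v\ne0$. So $u_n^*=0$ would give $|u_n|\le R^ne^{-n\ell_v+o(n)}$ with $\ell_v>0$. Our assumption excludes this for large $n$.

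Put $\xi_v=n\log R_v-\log|u_n|_v$, so that $\sum_v\delta_v\xi_v=n\log\rho$. By (4.3) and (4.4), the left side of (3.1) is at most
$$\sum_{v\in\mathcal S}\delta_v\xi_v-2n\log\rho+2\sum_{v\notin\mathcal S}\delta_v\xi_v+o(n)=\sum_{v\notin\mathcal S}\delta_v\xi_v-n\log\rho+o(n).$$
The last sum equals $\log(|u_n|/[u_n]_S)$. By (3.1) it is therefore at least $n(\log\rho-1-\varepsilon)$ for large $n$.

## 5. Prime factors of $T_n(b,c)$, $M_n(b,c)$ and $P_n(a)$

**Theorem 5.1.** *Let $b,c$ be integers satisfying (1.5), and let $u_n=T_n(b,c)$ or $u_n=M_n(b,c)$. Then $u_n\ne0$ for large $n$, the inequality (1.6) holds, and $P^+(u_n)\to\infty$.*

Proof. Comparing the coefficients of $b^{n+2-2k}c^k$ in (1.2), we find
$$2c(n+2)M_n(b,c)=bT_{n+1}(b,c)-dT_n(b,c).$$
If $c>0$, the terms of each sum in (1.2) have the same sign. Since $4^k/(2k+1)\le\binom{2k}k\le4^k$, we get $|u_n|^{1/n}\to R$ in this case.

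So Theorem 4.1 applies with $(A_n,B_n)=(1,0)$ and with $(A_n,B_n)=(-d,b)$. The factor $2c(n+2)$ is absorbed by $\varepsilon$, and (1.6) follows. Now take for $S$ the set of primes up to any given bound. As $\rho>e$, the number $u_n$ has a prime factor outside $S$ for all large $n$.

**Corollary 5.1.** *Let $S$ be a finite set of primes. For all large $n$,*
$$\frac{u_n}{[u_n]_S}>\begin{cases}2.14^n&\text{if $u_n$ is the central Delannoy number or the Schröder number,}\\1.1^n&\text{if $u_n$ is the Motzkin number or the central trinomial coefficient.}\end{cases}$$
*In each case $P^+(u_n)\to\infty$.*

Proof. Apply Theorem 5.1 with $(b,c)=(3,2)$ and $(1,1)$. We have $(3+2\sqrt2)/e>2.14$ and $3/e>1.1$.

**Theorem 5.2.** *Let $a\ne0,\pm1$ be rational. Then the greatest prime factor of the numerator of $P_n(a)$ tends to infinity with $n$. More precisely, let $q$ be the denominator of $(a-1)/2$, let $S$ be a finite set of primes and let $\varepsilon>0$. Then for all large $n$ the integer $u_n=q^nP_n(a)$ is nonzero and satisfies*
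$$\frac{|u_n|}{[u_n]_S}\ge\Big(\frac{q\max|a\pm\sqrt{a^2-1}|}{e^{1+\varepsilon}}\Big)^n\qquad\text{and}\qquad[u_n]_S\le e^{(1+\varepsilon)n}.$$

Proof. Write $(a-1)/2=s/q$ in lowest terms, and put $b=q+2s$ and $c=s(s+q)$. Then
$$bc\ne0,\qquad d=q^2,\qquad g=1,\qquad\rho=R=q\max|a\pm\sqrt{a^2-1}|.$$
By (1.3), $u_n=T_n(b,c)$. If $b^2$ were $-c$, $-2c$ or $-3c$, then $1/a^2=d/b^2$ would be $5$, $3$ or $7/3$. None of these is a rational square, so (1.5) holds.

Theorem 5.1 gives the first inequality, and the second follows from it because $|u_n|\le R^n$. Finally, every prime factor of $u_n$ which does not divide $q$ divides the numerator of $P_n(a)$.

**Corollary 5.2.** *Let $a$ be rational with $0<|a|<1$, and let $\varepsilon>0$. Then $|P_n(a)|\ge e^{-(1+\varepsilon)n}$ for all large $n$.*

Proof. Here $|a\pm\sqrt{a^2-1}|=1$. Take $S=\emptyset$ in Theorem 5.2.

**Remark 5.1.** The values $a=0,\pm1$ must be omitted from Theorem 5.2, because $|P_n(\pm1)|=1$ and $P_{2n+1}(0)=0$. Like Mahler's original theorem, our results are ineffective. We expect that $e^{1+\varepsilon}$ in (1.6) can be replaced by $e^\varepsilon$, but we have not proved this. For the three ratios $b^2/c=-1,-2,-3$ excluded in (1.5) we have $\rho<e$, and the method gives no information.
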